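# The two-point function of the 4-dimensional weakly self-avoiding walk at all distances and at fixed length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bauerschmidt, Brydges and Slade proved that the critical two-point function of the continuous-time weakly self-avoiding walk on $\mathbb Z^4$ decays like $|x|^{-2}$. We extend their theorem to a formula valid near the critical point at all distances, with the sharp exponential rate. This determines the asymptotics of the correlation length. We also obtain pointwise asymptotics for walks of fixed length, and prove the conjectured logarithmic corrections for the partition function and end-to-end distance, together with convergence to Brownian motion.

## 1. Results

Let $X$ be continuous-time simple random walk on $\mathbb Z^4$, started at $0$, with jump rate $8$. Let $I(T)=\int_0^T\!\int_0^T \mathbf 1\{X_s=X_t\}\,ds\,dt$. For $g>0$ define
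$$c_T(x)=E\big[e^{-gI(T)}\mathbf 1\{X_T=x\}\big],\qquad G_\nu(x)=\int_0^\infty c_T(x)e^{-\nu T}dT,$$
and put $c_T=\sum_xc_T(x)$ and $\chi(\nu)=\sum_xG_\nu(x)$. Let $\mathbb P_T$ be the law of $(X_t)_{t\le T}$ reweighted by $e^{-gI(T)}/c_T$. We write
$$p_s(x)=\frac{e^{-|x|^2/4s}}{(4\pi s)^2},\qquad \mathcal G_m(x)=\int_0^\infty e^{-m^2s}p_s(x)\,ds .$$
Thus $\mathcal G_0(x)=(2\pi|x|)^{-2}$, and $|x|^2\mathcal G_m(x)=e^{-(1+o(1))m|x|}$ as $m|x|\to\infty$.

### Previous results

The following hold for small $g>0$. They are the only results on the model that we use.

**(I1)** [2, Theorems 1.1 and 1.2]. There is $\nu_c=O(g)$ such that $\chi(\nu)<\infty$ if and only if $\nu>\nu_c$. For some $\mathsf A>0$,
$$\chi(\nu_c+\varepsilon)\sim \mathsf A\,\varepsilon^{-1}(\log \varepsilon^{-1})^{1/4}\qquad(\varepsilon\downarrow0).$$

**(I2)** [1, Theorem 1.1]. There is $\mathsf Z=1+O(g)$ such that
$$G_{\nu_c}(x)=\mathsf Z\,\mathcal G_0(x)\big(1+O(1/\log|x|)\big).$$
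The error is uniform in $g$; see the proof of Lemma 4.7 and Remark 4.9 in [1]. Hence $G_{\nu_c}(x)\le C_0|x|^{-2}$ for $|x|\ge R_0$, with $C_0,R_0\ge1$ independent of $g$.

**(I3)** [3, Theorem 1.1 and Section 2], building on [13]. As $\nu\downarrow\nu_c$, $\sum_x|x|^2G_\nu(x)\sim 8\chi(\nu)^2/\mathsf Z$. There are numbers $\mathsf Z_\nu\to\mathsf Z_{\nu_c}=\mathsf Z$ such that, with
$$m=m(\nu)=(\mathsf Z_\nu/\chi(\nu))^{1/2},$$
uniformly for $\nu\ge\nu_c$ near $\nu_c$ and $2\le|x|\le 1/m$,
$$G_\nu(x)=\mathsf Z_\nu\,\mathcal G_m(x)\big(1+O(1/\log|x|)\big).$$
In [3] this is written with the lattice Green function, which differs from $\mathcal G_m$ by $O(|x|^{-3})$ by the local central limit theorem [10].

For $m|x|\ge1$, the error bound in [3] decays only as a power of $m|x|$, and larger powers require smaller $g$. The asymptotics of the exponential decay rate is left open there. At fixed length, only asymptotics averaged over $T$ were available. The asymptotics of $c_T$, the end-to-end distance and the Brownian limit are stated as conjectures in [2, Section 1.3].

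Results of these types are known for $d\ge5$ [5, 6, 8, 11, 12]. The end-to-end distance is known on the four-dimensional hierarchical lattice [4].

### New results

In both theorems $g>0$ is fixed and sufficiently small.

**Theorem 1.** For $\nu\ge\nu_c$ sufficiently close to $\nu_c$ and **all** $|x|\ge2$,
$$G_\nu(x)=\mathsf Z_\nu\,\mathcal G_m(x)\Big(1+O\Big(\frac1{\log|x|}\Big)\Big)e^{\vartheta(\nu,x)\,m|x|},\qquad \lim_{\nu\downarrow\nu_c}\sup_x|\vartheta(\nu,x)|=0 .$$
In particular, the lower and upper limits of $-|x|^{-1}\log G_\nu(x)$ as $|x|\to\infty$ are both asymptotic to $m(\nu)$. The correlation length, defined as the inverse exponential decay rate, therefore satisfies
$$\xi(\nu_c+\varepsilon)\sim(\mathsf A/\mathsf Z)^{1/2}\,\varepsilon^{-1/2}(\log\varepsilon^{-1})^{1/8}.$$

The case $\nu=\nu_c$ is the main theorem of [1]. The new content is the uniform control beyond the scale $1/m$.

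**Theorem 2.** Let $V(T)=(\mathsf A/\mathsf Z)\,T(\log T)^{1/4}$. As $T\to\infty$:

1. $c_T\sim \mathsf A\,e^{\nu_cT}(\log T)^{1/4}$.
2. $\mathbb E_T|X_T|^p\sim\Gamma(2+p/2)\,(4V(T))^{p/2}$ for every $p>0$.
3. Under $\mathbb P_T$, the process $(X_{tT}/\sqrt{2V(T)})_{t\in[0,1]}$ converges in law to standard Brownian motion.
4. $c_T(x)\sim c_T\,p_{V(T)}(x)$, uniformly for $|x|/\sqrt{V(T)}$ in compact subsets of $(0,\infty)$. Also $c_T(x)\le Cc_TV(T)^{-2}e^{-c|x|/\sqrt{V(T)}}$ for all $x$ and $T\ge2$.

Part 4 gives the asymptotics of the integrand defining $G_{\nu_c}(x)$. On integration the two logarithmic corrections cancel, leaving the leading term of (I2).

### Method

We use induction on the memory of the interaction, an idea going back to Brydges and Spencer [5], but we use no lace expansion. At each scale, a transfer kernel is both dominated by a rank-one kernel and close to it on average. The spectral method of Nagaev and Guivarc'h (see [9]) then gives Gaussian estimates at longer times.

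Since the interaction is repulsive, increasing the memory preserves the domination. The average change is controlled by a first moment of order $g/D^2$, where $D$ is the current diffusion constant. The bound in (I2) keeps $D$ bounded below, which closes the induction.

## 2. Finite memory

Let $\Omega_t$ be the set of paths of duration $t$ started at $0$, and $P_t$ the random walk law on it. Write $X(\omega)$ for the endpoint of $\omega$, $o$ for the path of duration zero, and $\alpha\omega$ for concatenation. Segments of a path are translated to start at $0$. For measures, $\|\cdot\|$ is the total variation norm.

For $\tau\in(0,\infty]$ and $\omega\in\Omega_t$, set
$$H^\tau(\omega)=2g\iint_{0<s<s'<t,\ s'-s\le\tau}\mathbf 1\{\omega(s)=\omega(s')\}\,ds\,ds',\qquad \mu^\tau_t=e^{-\nu_ct-H^\tau}P_t .$$
Put $a^\tau(t,x)=\mu_t^\tau(X=x)$ and $a^\tau(t)=\|\mu^\tau_t\|$. We omit the superscript $\infty$ from $\mu$ and $a$, so $a(t,x)=e^{-\nu_ct}c_t(x)$.

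The measures $\mu^\tau_t$ decrease in $\tau$. They are invariant under lattice symmetries and time reversal. Dropping the interaction between two segments gives the *cutting inequality*
$$\mu^\tau_{s+t}(d(\omega\omega'))\le\mu^\tau_s(d\omega)\,\mu^\tau_t(d\omega').\tag{1}$$
So $a^\tau$ is submultiplicative. By the definition of $\nu_c$, $T^{-1}\log a(T)\to0$.

For paths $\alpha,\beta$ define a measure on $\Omega_t$ by
$$Q^\tau_t(\alpha,\beta;d\omega)=e^{-\nu_ct-H^\tau(\alpha\omega\beta)+H^\tau(\alpha)+H^\tau(\beta)}P_t(d\omega).$$
It decreases in $\tau$. It depends only on the last $\tau$ time units of $\alpha$ and the first $\tau$ units of $\beta$, and $Q_t^\tau(o,o;\cdot)=\mu_t^\tau$. If $\gamma$ has duration $s\ge\tau$, no interacting pair of times straddles it, so
$$Q^\tau_{t+s+t'}(\alpha,\beta;d(\omega\gamma\omega'))=Q^\tau_t(\alpha,\gamma;d\omega)\,\mu^\tau_s(d\gamma)\,Q^\tau_{t'}(\gamma,\beta;d\omega').\tag{2}$$

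Let $S=\Omega_\tau\cup\{o\}$. Given measurable $f_\pm:S\to(0,\infty)$, define
$$\rho=f_-f_+\mu^\tau_\tau,\qquad \bar\rho=\rho+\delta_o,\qquad K_t(\alpha,\beta;d\omega)=\frac{Q^\tau_t(\alpha,\beta;d\omega)}{f_-(\alpha)f_+(\beta)} .$$
Let $K_t(\alpha,\beta;x)$ be the mass of $\{X=x\}$, and let $\hat K_t(\alpha,\beta;k)=\sum_xe^{k\cdot x}K_t(\alpha,\beta;x)$ for $k\in\mathbb C^4$.

Split $[0,T]$ into *free intervals* of lengths $t_1,\dots,t_l\ge\tau$, separated by *spacers* of length $\tau$. Then (2) gives
$$\mu^\tau_T=f_-(o)f_+(o)\,K_{t_1}(o,\gamma_1;d\omega_1)\rho(d\gamma_1)K_{t_2}(\gamma_1,\gamma_2;d\omega_2)\cdots K_{t_l}(\gamma_{l-1},o;d\omega_l).\tag{3}$$

Let $b\in(0,\frac12)$ be a small absolute constant, fixed in Lemma 3.

**Definition.** A pair $(\tau,\sigma)$ with $\sigma\ge R_0$ is *good* if there are $f_\pm$ such that:

- **(G1)** $K_t(\alpha,\beta;x)\le500\,\sigma^{-4}e^{-|x|/\sigma}$ for all $t\in[\tau,3\tau]$, $\alpha,\beta\in S$ and $x\in\mathbb Z^4$.
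- **(G2)** $\big|\|\rho\|-1\big|\le b$ and $\int e^{|X|/\sigma}d\rho\le500$.
- **(G3)** $\iint|\hat K_\tau(\alpha,\beta;ik)-e^{-\sigma^2|k|^2}|\,\bar\rho(d\alpha)\bar\rho(d\beta)\le b$ for all $k\in[-\pi,\pi]^4$.

In Sections 3–5, the constants $c,C,r$ and all implied constants are absolute.

## 3. Gaussian estimates at a good scale

**Lemma 3.** If $b$ is small enough, there is $r\in(0,\frac14)$ with the following property. For each good pair there exist:

- an analytic function $\psi$ on $\{|k|\le r/\sigma\}\subset\mathbb C^4$, real for real $k$, with $|\psi|\le1/\tau$;
- numbers $\kappa=\psi(0)\ge0$ and $D>0$;
- functions $\phi_\pm:S\to[0,C]$ with $\phi_\pm(o)\ge\frac12$.

For $t\ge\tau$ and $\alpha,\beta\in S$, with $\Phi=\phi_-(\alpha)\phi_+(\beta)$, they satisfy the following.

**(a)** $\sigma^2/4\le D\tau\le C\sigma^2$, $\ \nabla\psi(0)=0$, and $\nabla^2\psi(k)=2D(\mathrm{Id}+O(\sigma^2|k|^2))$.

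**(b)** For $|k|\le r/\sigma$, $\ \hat K_t(\alpha,\beta;k)=e^{t\psi(k)}\big(\Phi+O(\sigma|k|+e^{-ct/\tau})\big)$.

**(c)** For $k\in[-\pi,\pi]^4$, $\ e^{-\kappa t}\hat K_t(\alpha,\beta;ik)=\Phi e^{-Dt|k|^2}+O(\sqrt{\tau/t})$.

**(d)** For real $h$ with $|h|\le r/\sigma$, and all $x$,
$$e^{h\cdot x-t\psi(h)}K_t(\alpha,\beta;x)=\Phi\,p_{Dt}(x-t\nabla\psi(h))+O\Big(\frac{\sigma|h|+\sqrt{\tau/t}}{(Dt)^2}\Big).$$

**(e)** $\int\phi_-\phi_+d\rho=e^{\kappa\tau}$. With $A_\pm=f_\pm(o)\phi_\pm(o)$ and $A=A_-A_+$,
$$a^\tau(t)=Ae^{\kappa t}(1+O(e^{-ct/\tau})),\qquad A\ge1 .$$

**Proof.** *Transfer operators.* For $s\ge2\tau$ and $|\mathrm{Re}\,k|\le1/(3\sigma)$, put
$$(\mathcal T_s(k)u)(\alpha)=\int\hat K_{s-\tau}(\alpha,\gamma;k)\,e^{k\cdot X(\gamma)}u(\gamma)\,\rho(d\gamma),\qquad \mathcal T=\mathcal T_{2\tau}.$$
By (2),
$$\hat K_{s+t}(\cdot,\beta;k)=\mathcal T_s(k)\hat K_t(\cdot,\beta;k),\qquad \mathcal T_s\mathcal T_{s'}=\mathcal T_{s+s'}.\tag{4}$$
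By (G1), $|\hat K_t|\le C$ for $t\in[\tau,3\tau]$. By (G2) and Cauchy–Schwarz, for $s\le4\tau$ the operator $\mathcal T_s(k)$ maps $L^2(\rho)$ to bounded functions on $S$, with norm at most $C$, and is analytic in $k$.

Operator norms below are on $L^2(\rho)$. Cauchy's estimate gives $\|\mathcal T(k)-\mathcal T(k')\|\le C\sigma|k-k'|$ when both real parts have modulus at most $1/(4\sigma)$. Let $\Pi$ be the orthogonal projection onto constants. The integrand in (G3) is bounded, so (G3) gives a Hilbert–Schmidt bound, and hence
$$\|\mathcal T(0)-\Pi\|\le C\sqrt b,\qquad\|\mathcal T(ik)\|\le e^{-\sigma^2|k|^2}+C\sqrt b\quad(k\in[-\pi,\pi]^4).\tag{5}$$

*The leading eigenvalue.* Take $b,r_1$ small and $|k|\le r_1/\sigma$. Integrate the resolvent of $\mathcal T(k)$ over the circles $|z-1|=\frac14$ and $|z|=\frac12$. This gives a simple eigenvalue $\lambda(k)$ and its rank-one projection $\Pi(k)$, both analytic, with
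$$|\lambda(k)-1|+\|\Pi(k)-\Pi\|\le C(\sqrt b+\sigma|k|)\le\tfrac1{10},\qquad\|\mathcal T(k)^j(1-\Pi(k))\|\le C2^{-j}.$$
Set $\psi=(2\tau)^{-1}\log\lambda$. It is real for real $k$.

Since $\mathcal T_s$ commutes with $\mathcal T$, we have $\mathcal T_s(k)\Pi(k)=\lambda_s(k)\Pi(k)$ for a scalar $\lambda_s(k)$. This scalar is continuous in $s$ and $k$ by dominated convergence. Also $\lambda_s(0)\ge0$, because $\mathcal T_s(0)$ and $\Pi(0)=\lim_j(\mathcal T(0)/\lambda(0))^j$ preserve positivity. If $s/(2\tau)=p/q$ is rational, then $\lambda_s^q=\lambda^p$. Continuity in $k$, and then in $s$, gives $\lambda_s=e^{s\psi}$ for all $s\ge2\tau$.

For $t\ge5\tau$, write $\hat K_t=\mathcal T\,\mathcal T_{t-3\tau}\hat K_\tau$ and insert $\Pi(k)+(1-\Pi(k))$ before $\hat K_\tau$. Uniformly on $S\times S$,
$$\hat K_t=e^{t\psi(k)}F_k+O(2^{-t/2\tau}),\qquad F_k(\alpha,\beta)=e^{-3\tau\psi(k)}\big[\mathcal T(k)\Pi(k)\hat K_\tau(\cdot,\beta;k)\big](\alpha).$$
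The function $F_k$ is bounded and analytic in $k$, so $F_k=F_0+O(\sigma|k|)$. The kernel $F_0$ has rank one, and it is nonnegative as a limit of nonnegative kernels.

By (G3), both $\hat K_\tau(o,\cdot\,;0)$ and $\hat K_\tau(\cdot,o;0)$ are within $C\sqrt b$ of $1$ in $L^2(\rho)$. Hence $F_0(o,o)=1+O(\sqrt b)$. Put $\phi_-=F_0(\cdot,o)$ and $\phi_+=F_0(o,\cdot)/F_0(o,o)$. Since $|\lambda|\ge\frac9{10}$, this proves (b) on $|k|\le r_1/\sigma$. For $t\le5\tau$, (b) only asserts boundedness.

*Proof of (e).* The formula for $a^\tau$ is (b) at $\alpha=\beta=o$, $k=0$. Submultiplicativity gives $a^\tau(t)\ge e^{\kappa t}$, so $A\ge1$. Since $a^\tau\ge a$, we have $\kappa\ge0$. For the integral identity, let $t\to\infty$ in
$$\hat K_{2t+\tau}(o,o;0)=\int\hat K_t(o,\gamma;0)\hat K_t(\gamma,o;0)\rho(d\gamma).$$

*Proof of (a).* For small real $h$, $\psi(h)$ is the exponential growth rate of $\sum_xe^{h\cdot x}a^\tau(t,x)$. So $\psi$ has the lattice symmetries. Its Taylor series therefore has no odd terms and has quadratic part $D\,k\cdot k$, which defines $D$. Cauchy's estimates give $|D|\le C\sigma^2/\tau$ and $\nabla^2\psi(k)=2D\,\mathrm{Id}+O(\sigma^4|k|^2/\tau)$ for $|k|\le r_1/(2\sigma)$.

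Apply (5) with $|k|=u/\sigma$, where $u$ is small, and take logarithms. This gives
$$2D\tau u^2/\sigma^2\ge u^2-Cu^4-C\sqrt b.$$
Choosing $u$ and then $b$ small yields $D\tau\ge\sigma^2/4$.

*Proof of (c) and (d).* Fix a small $r_2<r_1/4$. For real $h,k$ with $|h|,|k|\le r_2/\sigma$,
$$\psi(h+ik)=\psi(h)+ik\cdot\nabla\psi(h)-D|k|^2\big(1+O(\sigma^2|h|^2+\sigma^2|k|^2)\big),$$
where the $O$-term has modulus at most $\frac12$. By (b),
$$\begin{aligned}&\big|e^{-t\psi(h)}\hat K_t(\alpha,\beta;h+ik)-\Phi e^{itk\cdot\nabla\psi(h)-Dt|k|^2}\big|\\&\qquad\le Ce^{-Dt|k|^2/4}\big(\sigma|h|+\sigma|k|+e^{-ct/\tau}\big).\end{aligned}\tag{6}$$

Now let $k\in[-\pi,\pi]^4$ with $|k|\ge r_2/\sigma$, and let $|h|\le r/\sigma$. If $r$ and $b$ are small in terms of $r_2$, then (5) gives $\|\mathcal T(h+ik)\|\le e^{-c}\lambda(h)$. For $t\ge3\tau$, write $t=2j\tau+t'$ with $j\ge1$ and $t'\in[\tau,3\tau]$. By (4),
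$$e^{-t\psi(h)}|\hat K_t(\alpha,\beta;h+ik)|\le Ce^{-ct/\tau}\|\hat K_\tau(\alpha,\cdot\,;h+ik)e^{h\cdot X}\|_{L^2(\rho)}\|\hat K_{t'}(\cdot,\beta;h+ik)\|_{L^2(\rho)}.$$
Both norms are bounded, which together with (6) proves (c).

By Plancherel, (G1) and (G2), the square of each norm has integral at most $C\sigma^{-4}$ over $k\in[-\pi,\pi]^4$. So these frequencies contribute $O(\sigma^{-4}e^{-ct/\tau})$ to the Fourier inversion integral, as does the Gaussian tail. Integrating (6) over the remaining frequencies proves (d). For $t\le3\tau$, both claims follow from (G1). ∎

In particular, $f_-(o)f_+(o)\le4A$. For $t\ge\tau$ and real $|h|\le r/\sigma$,
$$\hat K_t(\alpha,\beta;h)\le Ce^{t\psi(h)},\qquad e^{h\cdot x}K_t(\alpha,\beta;x)\le\frac{Ce^{t\psi(h)}}{(Dt)^2},\qquad\int e^{h\cdot X}d\rho\le C.\tag{7}$$

## 4. Interactions beyond the memory

Let $T\ge6\tau$. Call a pair $0<s<s'<T$ *interior* if $s'-s>\tau$, $s'\ge3\tau$ and $s\le T-3\tau$. On $\Omega_T$ we have
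$$H^\infty-H^\tau=U+U_0+U_1 .$$
Here $U$ is the contribution of interior pairs. The terms $U_0$ and $U_1$ are the values of $H^\infty-H^\tau$ on the first and last segments of duration $3\tau$. Set
$$\theta=g/D^2,\qquad\eta(\tau)=a^\tau(3\tau)-a(3\tau).$$

**Lemma 4.** For a good pair, $T\ge6\tau$ and $\tau'\ge3\tau$,
$$\kappa\le C\theta/\tau,\qquad\|\mu^\tau_T-\mu_T\|\le CAe^{\kappa T}\big(\eta(\tau)+\theta T/\tau\big),\qquad\eta(\tau')\le C\theta Ae^{3\kappa\tau'}.$$

**Proof.** For an interior pair, let $J=[s,s']\cap[2\tau,T-2\tau]$. Then $|J|\ge\tau$ and $|J|\ge s'-s-4\tau$, so $|J|\ge(s'-s)/5$. Apply (3) with three free intervals, the middle one being $J$.

Given the other four segments, the event $\omega(s)=\omega(s')$ fixes the displacement across $J$. By (7),
$$\mu^\tau_T(\omega(s)=\omega(s'))\le CAe^{\kappa T}D^{-2}(s'-s)^{-2}.\tag{8}$$
Therefore $\int U\,d\mu^\tau_T\le CAe^{\kappa T}\theta T/\tau$.

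We have $U_0+U_1\le18g\tau^2$. For large $T$, Jensen's inequality and Lemma 3(e) give
$$a(T)\ge a^\tau(T)\exp(-18g\tau^2-C\theta T/\tau).$$
Comparing growth rates proves the first claim.

For the second, use
$$1-e^{-U-U_0-U_1}\le U+(1-e^{-U_0})+(1-e^{-U_1}).$$
By (1), each of the last two terms has integral at most $\eta(\tau)a^\tau(T-3\tau)$.

For the third, $\eta(\tau')\le\int(H^\infty-H^{\tau'})\,d\mu^\tau_{3\tau'}$. Every pair with $s'-s>\tau'$ is interior, so (8) applies. ∎

## 5. The induction

**Proposition 5.** There are absolute constants $\tau_0,M\ge6$ such that the following holds for all small $g$. For each $n\ge0$ there is a good pair $(\tau_n,\sigma_n)$ with $\tau_n=M^n\tau_0$. The associated quantities satisfy
$$D_n\ge cA_n,\qquad\eta(\tau_{n+1})\le Cg/A_n,\qquad \tfrac12A_n\le a(T)\le2A_n\quad(\tau_{n+1}\le T\le2\tau_{n+1}).\tag{9}$$

**Proof.** The induction hypothesis is that $(\tau,\sigma)$ is good and
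$$\sigma^2\ge g^{1/4}\tau,\qquad\eta(\tau)\le g^{1/2}.\tag{10}$$
We will use the elementary bound
$$e^{|x|/\sigma}\le\sum_{i=1}^4\big(e^{2x_i/\sigma}+e^{-2x_i/\sigma}\big),\qquad\text{and}\qquad 8e^4<440.\tag{11}$$

**Base case.** Take $\sigma_0^2=\tau_0$ large and $f_\pm=1$. First suppose $g=0$. Then $Ee^{k\cdot X_t}=\exp(2t\sum_i(\cosh k_i-1))$. Fourier inversion gives
$$P(X_t=x)\le e^{-h\cdot x}\,Ee^{h\cdot X_t}\,P(X_t=0).$$
Take $h$ parallel to $x$ with $|h|=1/\sigma_0$, and recall that $P(X_t=0)\sim(4\pi t)^{-2}$. This gives (G1) with constant $e^4$. By (11), the exponential moment in (G2) is at most $450$. Also $Ee^{ik\cdot X_t}-e^{-t|k|^2}\to0$ uniformly on $[-\pi,\pi]^4$, so (G3) holds with $b/2$.

Fix such a $\tau_0$. For small $g>0$, all the weights involved change by a factor $1+O(g\tau_0^2)$, uniformly in the paths. So (G1)–(G3) and (10) hold.

**Inductive step.** Set
$$\tau'=M\tau,\qquad\sigma'^2=D\tau',\qquad\delta=M^{-1/8}.$$
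Then $\sigma/\sigma'\le2M^{-1/2}$. We choose $M$ large, and then $g$ small depending on $M$. No constant $C$ depends on $M$.

By (10), $\theta\le16g^{1/2}$. So for small $g$, Lemma 4 gives
$$e^{\kappa T}\le1+\delta,\qquad\|\mu^\tau_T-\mu_T\|\le\delta A\qquad(\tau'\le T\le5\tau').\tag{12}$$
Together with Lemma 3(e), this proves the last claim in (9).

*Step 1: the diffusion constant.* Let $\mathcal R=\{x:\sigma'\le|x|\le2\sigma'\}$. Lemma 3(d) with $h=0$ gives $\sum_{x\in\mathcal R}a^\tau(T,x)\ge cA$ for $T\in[\tau',2\tau']$. By (12), the same holds for $a$, with $c/2$. Hence, by (I2),
$$\tfrac12cA\tau'\le\sum_{x\in\mathcal R}G_{\nu_c}(x)\le C\sigma'^2=CD\tau'.$$
Thus $D\ge cA\ge c$. Lemma 4 now gives $\eta(\tau')\le CgA/D^2\le Cg/A$. This proves (9), and also (10) for $(\tau',\sigma')$.

It remains to show that $(\tau',\sigma')$ is good. On paths longer than $\tau$, evaluate $f_-,\phi_-$ on the final segment of duration $\tau$, and $f_+,\phi_+$ on the initial segment. Define
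$$f'_\pm=f_\pm\,(\phi_\pm+\delta)\quad\text{on }\Omega_{\tau'}\cup\{o\}.$$
Let $K'_t$ and $\rho'$ be the resulting objects with memory $\tau'$. We compare them with their analogues for the old memory:
$$\tilde K_t(\alpha,\beta;\cdot)=\frac{Q^\tau_t(\alpha,\beta;\cdot)}{f'_-(\alpha)f'_+(\beta)}\ge K'_t(\alpha,\beta;\cdot),\qquad\tilde\rho=f'_-f'_+\mu^\tau_{\tau'}\ge\rho'.$$

*Step 2: (G1).* Let $t\in[\tau',3\tau']$. Choose $h$ with $|h|=1/\sigma'$ and $h\cdot x=|x|/\sigma'$. Then $t\psi(h)\le4$. For large $M$, Lemma 3(d) gives
$$\tilde K_t(\alpha,\beta;x)\le e^4\sigma'^{-4}e^{-|x|/\sigma'}\frac{\phi_-(\alpha)\phi_+(\beta)+CM^{-1/2}}{(\phi_-(\alpha)+\delta)(\phi_+(\beta)+\delta)}\le e^4\sigma'^{-4}e^{-|x|/\sigma'}.$$

*Step 3: the exponential moment.* Separate the first and last segments $\gamma_1,\gamma_2$ of duration $\tau$. For real $|h|\le2/\sigma'$,
$$\begin{aligned}\int e^{h\cdot X}d\tilde\rho&=\iint(\phi_+(\gamma_1)+\delta)\,\hat K_{\tau'-2\tau}(\gamma_1,\gamma_2;h)\,(\phi_-(\gamma_2)+\delta)\,e^{h\cdot(X(\gamma_1)+X(\gamma_2))}\rho(d\gamma_1)\rho(d\gamma_2)\\&=e^{\sigma'^2|h|^2}(1+O(\delta)).\end{aligned}$$
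The second line uses Lemma 3(a), (b), (e), together with (G2) and (12). Hence $\|\tilde\rho\|=1+O(\delta)$. By (11), $\int e^{|X|/\sigma'}d\rho'\le500$.

The same decomposition and (7) show that, for $\tau'\le t\le3\tau'$,
$$\int\Big(f_++\frac1{f_-(o)}\Big)\Big(f_-+\frac1{f_+(o)}\Big)d\mu^\tau_t\le C.\tag{13}$$

*Step 4: closeness for the old memory.* Let $\pi=\tilde\rho+\delta_o$ and $\pi'=\rho'+\delta_o$. By Lemma 3(c) and (12),
$$|\hat{\tilde K}_{\tau'}(\alpha,\beta;ik)-e^{-\sigma'^2|k|^2}|\le\frac{C\delta}{(\phi_-(\alpha)+\delta)(\phi_+(\beta)+\delta)}.$$
By (13) and $\phi_\pm(o)\ge\frac12$, we have $\int(\phi_\pm+\delta)^{-1}d\pi\le C$. Therefore
$$\iint|\hat{\tilde K}_{\tau'}(\alpha,\beta;ik)-e^{-\sigma'^2|k|^2}|\,\pi(d\alpha)\pi(d\beta)\le C\delta.\tag{14}$$

*Step 5: changing the memory.* Consider the measures
$$\Lambda=\pi(d\alpha)\tilde K_{\tau'}(\alpha,\beta;d\omega)\pi(d\beta),\qquad\Lambda'=\pi'(d\alpha)K'_{\tau'}(\alpha,\beta;d\omega)\pi'(d\beta).$$
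With $\zeta=\alpha\omega\beta$, we have $\Lambda'=e^{-(H^{\tau'}-H^\tau)(\zeta)}\Lambda$. We claim that
$$\|\Lambda-\Lambda'\|\le C\delta.\tag{15}$$

On the part where $\alpha,\beta\ne o$, $\Lambda$ equals $f'_+(\zeta)f'_-(\zeta)\mu^\tau_{3\tau'}(d\zeta)$. Attach to $\zeta$ a prefix and a suffix, each of duration $\tau'$, and integrate them out. By Lemma 3(b) and (12), the resulting factors satisfy
$$\frac{\|Q^\tau_{\tau'}(o,\zeta;\cdot)\|}{A_-}=f'_+(\zeta)+O(\delta)f_+(\zeta),\qquad\frac{\|Q^\tau_{\tau'}(\zeta,o;\cdot)\|}{A_+}=f'_-(\zeta)+O(\delta)f_-(\zeta).$$
By (2) and (13), this part of $\Lambda$ is within $C\delta$ of the $\zeta$-marginal of $A^{-1}\mu^\tau_{5\tau'}$.

If $\alpha=o$, the factor $f'_+(\zeta)$ in $\Lambda$ is replaced by
$$1/f'_-(o)=1/A_-+O(\delta)/f_-(o),$$
and we attach no prefix. The case $\beta=o$ is symmetric.

So each of the four parts of $\Lambda$ is within $C\delta$ of a marginal of $A^{-1}\mu^\tau_T$, for some $T\in\{\tau',3\tau',5\tau'\}$. The quantity $(H^{\tau'}-H^\tau)(\zeta)$ is at most $H^\infty-H^\tau$ evaluated on the whole extended path. Hence (12) gives (15).

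Now $\Lambda-\Lambda'\ge\pi'(\tilde K_{\tau'}-K'_{\tau'})\pi'\ge0$. So (14) and (15) give
$$\iint|\hat K'_{\tau'}(\alpha,\beta;ik)-e^{-\sigma'^2|k|^2}|\,\pi'(d\alpha)\pi'(d\beta)\le C\delta.$$
Taking $k=0$ here and in (14), and using (15) again, gives $\|\pi'\|^2=\|\pi\|^2+O(\delta)$. Thus $\|\rho'\|=1+O(\delta)$. Choosing $M$ so that these errors are at most $b$ completes (G2) and (G3). ∎

## 6. Fixed-length asymptotics

From now on $g$ is fixed and constants may depend on it. Write $\mu^n_t=\mu_t^{\tau_n}$ and $a_n=a^{\tau_n}$.

### Proof of Theorem 2, parts 1 and 2

Apply Karamata's Tauberian theorem [7, XIII.5] to (I1) and (I3). It gives
$$\int_T^{2T}a(t)\,dt\sim\mathsf AT(\log T)^{1/4},\qquad\int_T^{2T}\sum_x|x|^2a(t,x)\,dt\sim\frac{12\mathsf A^2}{\mathsf Z}T^2(\log T)^{1/2}.\tag{16}$$
The first relation, (9) and Lemma 4 show that
$$A_n\asymp n^{1/4},\qquad\theta_n+\kappa_n\tau_n=O(n^{-1/2}),\qquad\eta(\tau_n)=O(n^{-1/4}).\tag{17}$$

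Let $n=n(T)$ be the largest integer with $n^{1/4}\tau_n\le T$. Then $T/\tau_n\asymp n^{1/4}$ and $\kappa_nT\to0$. Uniformly in $t\in[T,2T]$, Lemmas 3 and 4 give
$$\|\mu^n_t-\mu_t\|=O(n^{-1/4})A_n,\qquad A_n^{-1}\int e^{k\cdot X/\sqrt{D_nt}}\,d\mu^n_t\to e^{k\cdot k}\quad(k\in\mathbb C^4).\tag{18}$$
Hence $a(t)\sim A_n$. Under $\mathbb P_t$, the variable $X_t/\sqrt{D_nt}$ converges to the law with density $p_1$. Since $\mu_t\le\mu^n_t$, its exponential moments stay bounded, so all its moments converge.

In particular, $\sum_x|x|^2a(t,x)\sim8A_nD_nt$. Comparison with (16) yields
$$A_{n(T)}\sim\mathsf A(\log T)^{1/4},\qquad D_{n(T)}T\sim V(T).\tag{19}$$
This proves parts 1 and 2. It also gives $D_n\asymp A_n$ and $\sigma_n^2\asymp V(\tau_n)$. ∎

### Upper bounds

For $T\in[\tau_j,\tau_{j+1}]$, apply (7) at scale $j$ with $|h|=r/\sigma_j$. By monotonicity in the memory, for every $n\ge j$,
$$a(T,x)\le a_n(T,x)\le C(\log T)^{1/4}V(T)^{-2}e^{-c|x|/\sqrt{V(T)}}.\tag{20}$$
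For $T\le\tau_0$ we have $\mu^n_T\le CP_T$, and hence $a(T,x)\le Ce^{-2|x|}$. This proves the upper bound in part 4.

Write $\omega^*=\sup_s|\omega(s)|$.

**Lemma 6.** For $t\le3\tau_n$, $\ \int(\omega^*)^{40}d\mu^n_t\le CA_n^3\sigma_n^{40}$.

**Proof.** The bounds just proved give $a_n(u)\le CA_n$ for $u\le3\tau_n$. They also give $\int|X|^{40}d\mu^n_u\le CA_n(D_nu)^{20}$ for $1\le u\le3\tau_n$. Cutting twice, for integers $0\le i<j\le t$,
$$\int|\omega(j)-\omega(i)|^{40}d\mu^n_t\le CA_n^3(D_n(j-i))^{20}.$$
Every interval $[0,j]$ is a union of dyadic intervals, at most one of each length. So the $L^{40}(\mu^n_t)$ norm of $\max_{j\le t}|\omega(j)|$ is at most
$$CA_n^{3/40}\sum_{1\le2^l\le t}(t2^{-l})^{1/40}(D_n2^l)^{1/2}\le CA_n^{3/40}\sigma_n.$$
By cutting again, the 40th powers of the oscillations within unit intervals have total integral at most $CA_n^2\tau_n$. This is at most $CA_n^3\sigma_n^{40}$. ∎

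### Proof of Theorem 2, part 3

Take $n=n(T)$, and drop the index from $\tau,\sigma,A,D,\kappa$. By (18) and (19), it suffices to work under $\mu^n_T/a_n(T)$ and to scale space by $\sqrt{DT}$.

*Finite-dimensional distributions.* Fix $0=t_0<\dots<t_l=1$ and $q_1,\dots,q_l\in\mathbb R^4$. Put $k_j=q_j/\sqrt{DT}$, so that $\sigma|k_j|\to0$. Use (3) with spacers $[t_jT,t_jT+\tau]$ for $0<j<l$.

By Lemma 3(b), the $j$th free interval contributes
$$\phi_-(\alpha)\phi_+(\beta)e^{-(t_j-t_{j-1})|q_j|^2}+o(1)$$
to the joint characteristic function of the increments, uniformly in its boundary paths $\alpha,\beta$. Each spacer then contributes $\int e^{ik_{j+1}\cdot X}\phi_-\phi_+d\rho$, which tends to $1$ by (G2) and Lemma 3(e). The end factors multiply to $A\sim a_n(T)$. So the characteristic function converges to $\prod_je^{-(t_j-t_{j-1})|q_j|^2}$.

*Tightness.* Divide $[0,T]$ into $N\asymp n^{1/4}$ equal intervals, of length in $[2\tau,3\tau]$. For grid times $u<u'$, use (3) with $[u,u']$ as a free interval. Apply (7) on that interval with $|h|=\frac r2(D(u'-u))^{-1/2}$, and with $h=0$ elsewhere.

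This bounds the expectation of $e^{h\cdot(\omega(u')-\omega(u))}$ by $C$. Hence the fourth moment of the increment is at most $C(D(u'-u))^2$. By Kolmogorov's criterion, the rescaled linear interpolations along the grid are tight.

By (1), the law of a grid segment of duration $t$ is at most $CA\mu^n_t$. By Lemma 6, for fixed $\epsilon>0$, the probability that some grid segment has $\omega^*>\epsilon\sqrt{DT}$ is at most
$$C_\epsilon NA^4(\tau/T)^{20}=O(n^{1/4+1-5}).$$
So the path and its interpolation have the same limit. ∎

## 7. A pointwise estimate

The next estimate allows $T/\tau_n$ to be arbitrarily large. This is what gives access to distances far beyond the correlation length.

**Proposition 7.** Let $n\to\infty$, with $T$ and $x$ varying so that
$$n^{1/20}\le|x|/\sigma_n=o(T/\tau_n).\tag{21}$$
Then
$$\log\frac{a(T,x)}{A_n\,p_{D_nT}(x)}=o\Big(1+\frac{|x|^2}{D_nT}\Big)+O\Big(n^{-1/2}\frac T{\tau_n}\Big).$$

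**Proof.** Drop the index from the quantities of Lemma 3. By (21), $T/\tau\to\infty$ and $\sigma|x|/(DT)\to0$. By Lemma 3(a), the equation $\nabla\psi(h)=x/T$ has a real solution
$$h=\frac{x}{2DT}+o\Big(\frac{|x|}{DT}\Big).$$
In particular $\sigma|h|\to0$. Lemma 3(d) and (a) give
$$a_n(T,x)\sim\frac{Ae^{T\psi(h)-h\cdot x}}{(4\pi DT)^2},\qquad T\psi(h)-h\cdot x=\kappa T-(1+o(1))\frac{|x|^2}{4DT}.\tag{22}$$

Let $\mathbb Q$ be $\mu^n_T$ conditioned on $X=x$. Then
$$a(T,x)=a_n(T,x)\,\mathbb Q[e^{-U-U_0-U_1}].$$
By (17) and (22), it suffices to prove that
$$\mathbb Q[e^{-U-U_0-U_1}]\ge(1-o(1))e^{-C\theta T/\tau}.\tag{23}$$

*The ends of the path.* Let $F$, with values in $[0,1]$, depend on the first $3\tau$ time units. Cut at time $3\tau$, bound the remaining segment by (7), and divide by (22). With Hölder's inequality, this gives
$$\mathbb Q[F]\le C\int Fe^{h\cdot X}d\mu^n_{3\tau}\le CA^{1/4}\Big(\int F\,d\mu^n_{3\tau}\Big)^{3/4}.$$
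For $F=1-e^{-U_0}$, the last integral is $\eta(\tau)=O(n^{-1/4})$. For the indicator that the first segment has $\omega^*\ge|x|/2$, it is $O(n^{3/4-2})$, by Lemma 6 and (21). Since $A^{1/4}\asymp n^{1/16}$, we get $\mathbb Q[F]\to0$ in both cases. The same holds at the other end, by time reversal.

Let $\mathcal E$ be the event that both end segments have $\omega^*<|x|/2$, and put $W=\mathbf 1_{\mathcal E}e^{-U_0-U_1}$. Then $\mathbb Q[W]\to1$. On $\mathcal E$ the two ends of the path do not meet. So on $\mathcal E$ we have $U=U'$, where $U'$ counts only the interior pairs with $\max(s,T-s')>3\tau$.

*The remaining pairs.* Take such a pair and put $u=s'-s$. By time reversal we may assume $s\ge T-s'$. Then $s>3\tau$ and $s\ge(T-u)/2$.

Use the decomposition from the proof of Lemma 4. The middle free interval has length at least $u/5$. The first has length $s-\tau\ge(T-u)/3$. Given the spacers and the last free segment, the conditions $\omega(s)=\omega(s')$ and $X=x$ fix the displacements across both of these intervals.

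Distribute the factor $e^{h\cdot x}$ over the five segments, apply (7), and divide by (22). This gives
$$\mathbb Q(\omega(s)=\omega(s'))\le\frac{CT^2}{D^2u^2(T-u)^2}.$$
Therefore
$$\mathbb Q[U']\le C\theta\int_\tau^{T-3\tau}\frac{T^2\,du}{u^2(T-u)}\le C\theta\,T/\tau.$$
Jensen's inequality for the probability measure $W\mathbb Q/\mathbb Q[W]$ gives
$$\mathbb Q[We^{-U'}]\ge\mathbb Q[W]\exp\big(-\mathbb Q[U']/\mathbb Q[W]\big).$$
This proves (23). ∎

**Proof of Theorem 2, part 4.** Take $n=n(T)$ and $|x|\asymp\sqrt{V(T)}$. Then $|x|/\sigma_n\asymp n^{1/8}$ and $T/\tau_n\asymp n^{1/4}$. So Proposition 7 applies, with error $o(1)$, and (19) gives the asymptotic formula. The upper bound was proved in (20). ∎

## 8. Proof of Theorem 1

For $m|x|\le1$, use (I2) and (I3), with $\vartheta=0$. For $m|x|\ge1$, we must show that
$$\log\frac{G_\nu(x)}{\mathsf Z\,\mathcal G_m(x)}=o(m|x|)\tag{24}$$
along every sequence with $\varepsilon=\nu-\nu_c\downarrow0$. Passing to subsequences, we may assume $m|x|\to y\in[1,\infty]$. Recall that
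$$G_\nu(x)=\int_0^\infty e^{-\varepsilon T}a(T,x)\,dT,\qquad m^{-2}\sim V(1/\varepsilon).$$
Times $T\le\tau_0$ contribute $O(e^{-2|x|})$, which is negligible.

### The case $y<\infty$

Substitute $V(T)=u|x|^2$, and note that $V'(T)\sim(\mathsf A/\mathsf Z)(\log T)^{1/4}$. For fixed $u>0$ we have $V(T)/V(1/\varepsilon)\to uy^2$, and so $\varepsilon T\to uy^2$. By Theorem 2, with $e_1$ a unit vector,
$$e^{-\varepsilon T}\frac{|x|^4a(T,x)}{V'(T)}\longrightarrow\mathsf Z\,e^{-y^2u}p_u(e_1).$$
By (20), the left side is at most $Cu^{-2}e^{-c/\sqrt u}$. Dominated convergence gives $|x|^2G_\nu(x)\to\mathsf Z\mathcal G_y(e_1)$. Since $|x|^2\mathcal G_m(x)\to\mathcal G_y(e_1)$, this proves (24).

### The case $y=\infty$

We must show that $|x|^2G_\nu(x)=e^{-(1+o(1))m|x|}$. Take $n=n(1/\varepsilon)$ and drop the index. By (17) and (19),
$$Dm^2\sim\varepsilon,\qquad\varepsilon\tau\asymp n^{-1/4},\qquad m\sigma\asymp n^{-1/8},\qquad\kappa=o(\varepsilon),\qquad A\asymp D.$$

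*Upper bound.* Fix a small $\delta>0$. For $T\ge\tau$, take $h$ parallel to $x$ with
$$|h|=(1-\delta)m+\delta(DT)^{-1/2}.$$
Eventually $\sigma|h|\le3\delta\le r$. By Lemma 3(a) and convexity of the square, eventually
$$T\psi(h)\le\kappa T+(1+C\delta^2)\big((1-\delta)Dm^2T+\delta\big)\le\varepsilon T+1$$
for all $T\ge\tau$. So (7) gives
$$\int_\tau^\infty e^{-\varepsilon T}a(T,x)\,dT\le Ce^{-(1-\delta)m|x|}\int_0^\infty\frac{Ae^{-\delta|x|/\sqrt{DT}}}{(DT)^2}\,dT\le\frac{C_\delta}{|x|^2}e^{-(1-\delta)m|x|}.$$
For $\tau_0\le T\le\tau$ we have $V(T)\le C\sigma^2=o(m^{-2})$. By (20), these times contribute at most
$$Ce^{-m|x|}\int_0^\infty v^{-2}e^{-c|x|/(2\sqrt v)}\,dv\le C|x|^{-2}e^{-m|x|}.$$
Since $\delta$ is arbitrary, the upper bound follows.

*Lower bound.* Let $T_*=|x|/(2Dm)$, and restrict the integral to $T\in[T_*,T_*+1/\varepsilon]$. Since $\varepsilon T_*\to\infty$, uniformly on this interval
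$$T\sim T_*,\qquad\varepsilon T\sim\frac{|x|^2}{4DT}\sim\frac{m|x|}2.$$
Condition (21) holds, because
$$\frac{|x|}\sigma\ge\frac1{m\sigma}\asymp n^{1/8},\qquad\frac{|x|\tau}{\sigma T}\asymp m\sigma\to0.$$
Also $n^{-1/2}T/\tau\asymp n^{-1/4}\varepsilon T=o(m|x|)$. Proposition 7 therefore gives
$$G_\nu(x)\ge\frac{A}{\varepsilon(DT_*)^2}\,e^{-(1+o(1))m|x|}.$$
The prefactor equals $4Am^2/(\varepsilon|x|^2)$, which is comparable to $|x|^{-2}$. This proves (24) and completes the proof of Theorem 1. ∎

## References

1. R. Bauerschmidt, D. C. Brydges, G. Slade. Critical two-point function of the 4-dimensional weakly self-avoiding walk. *Commun. Math. Phys.* 338 (2015). arXiv:1403.7268.
2. R. Bauerschmidt, D. C. Brydges, G. Slade. Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis. *Commun. Math. Phys.* 337 (2015). arXiv:1403.7422.
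3. R. Bauerschmidt, G. Slade, A. Tomberg, B. C. Wallace. Finite-order correlation length for 4-dimensional weakly self-avoiding walk and $|\varphi|^4$ spins. *Ann. Henri Poincaré* 18 (2017). arXiv:1511.02790.
4. D. C. Brydges, J. Z. Imbrie. End-to-end distance from the Green's function for a hierarchical self-avoiding walk in four dimensions. *Commun. Math. Phys.* 239 (2003).
5. D. C. Brydges, T. Spencer. Self-avoiding walk in 5 or more dimensions. *Commun. Math. Phys.* 97 (1985).
6. H. Duminil-Copin, R. Panis. An alternative approach for the mean-field behaviour of weakly self-avoiding walks in dimensions $d>4$. *Probab. Theory Related Fields* (2025). arXiv:2410.03649.
7. W. Feller. *An Introduction to Probability Theory and Its Applications*, Vol. II. Wiley, 1971.
8. T. Hara, G. Slade. Self-avoiding walk in five or more dimensions. I. The critical behaviour. *Commun. Math. Phys.* 147 (1992).
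9. H. Hennion, L. Hervé. *Limit Theorems for Markov Chains and Stochastic Properties of Dynamical Systems by Quasi-Compactness*. Lecture Notes in Math. 1766, Springer, 2001.
10. G. F. Lawler, V. Limic. *Random Walk: A Modern Introduction*. Cambridge University Press, 2010.
11. Y. Liu, G. Slade. Crossover from subcritical to critical decay: random walk, self-avoiding walk, percolation. arXiv:2605.15545.
12. G. Slade. The near-critical two-point function and the torus plateau for weakly self-avoiding walk in high dimensions. arXiv:2008.00080.
13. G. Slade, A. Tomberg. Critical correlation functions for the 4-dimensional weakly self-avoiding walk and $n$-component $|\varphi|^4$ model. *Commun. Math. Phys.* 342 (2016). arXiv:1412.2668.
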